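\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,stmaryrd,a4wide,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thmA}{Theorem~\ref{thm:main}}
\newtheorem*{thmB}{Theorems~\ref{thm:hom} and~\ref{thm:indep}}
\newtheorem*{thmC}{Theorem~\ref{thm:tangles}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\bN}{\mathbb N}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bR}{\mathbb R}
\newcommand{\bF}{\mathbb F}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\sV}{\mathsf V}
\newcommand{\St}{\mathbf{St}}
\newcommand{\br}[1]{\llbracket #1\rrbracket}
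\DeclareMathOperator{\Sk}{Sk}
\DeclareMathOperator{\BN}{BN}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Nat}{Nat}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Alg}{Alg}
\DeclareMathOperator*{\colim}{colim}

\title[Monoidal categorification of skein algebras]{Khovanov homology, monoidal categorification of skein algebras and the blob 2-category}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every compact connected oriented surface we construct a monoidal stable $\infty$-category over $\bF_2$ whose Grothendieck ring is the Kauffman bracket skein algebra of the surface. Links in the thickened surface define objects, stacking becomes the tensor product, and an exact functor recovers the homology of Asaeda, Przytycki and Sikora. For surfaces with boundary we compute the morphism complexes and extend the construction to tangles. The case of the annulus categorifies the blob category.
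\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Lacabanne, Naisse and Vaz~\cite{LNV} categorified the blob algebra, lifting its product to a composition of functors. Among the problems they left open are a Khovanov invariant for links in handlebodies and a construction of their categorification from explicit complexes. The blob algebra is a skein algebra of the annulus, so these problems belong to a larger one: to lift the \emph{product} of the skein algebra of a surface to Khovanov homology. In this paper we do so for all oriented surfaces, with coefficients in $\bF_2$.

\subsection{State of the art}

\subsubsection{Skein algebras and the blob algebra}
The Kauffman bracket skein algebra $\Sk(\Sigma)$ of Przytycki and Turaev is spanned by framed links in $\Sigma\times\bR$, and its product puts one link above another. It quantizes the $SL_2$-character variety of $\Sigma$. Allowing endpoints gives a skein category. For the annulus, specializing the core loop turns this into the blob category, which describes the $U_q(\mathfrak{sl}_2)$-intertwiners between the modules $M(\lambda)\otimes V^{\otimes r}$, with $M(\lambda)$ a generic Verma module~\cite{ILZ,LNV}.

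\subsubsection{Categorifying the skein module}
Asaeda, Przytycki and Sikora~\cite{APS} extended Khovanov homology to links in thickened surfaces. Bar-Natan's cobordism categories~\cite{BN} and the foam categories of Queffelec and Wedrich~\cite{QW} give refinements of this invariant. Hogancamp, Rose and Wedrich~\cite{HRW} built dg-categories for surfaces with boundary by gluing Bar-Natan categories of disks with bar complexes. These constructions categorify the skein \emph{module}.

\subsubsection{Categorifying the product}
D.~Thurston~\cite{Th} asked for a monoidal categorification of $\Sk(\Sigma)$, in connection with positive bases. Queffelec and Wedrich~\cite{QW} defined a candidate stacking bifunctor for $\mathfrak{gl}_2$ foams and conjectured that it extends to a monoidal structure. Queffelec~\cite{Qu} proved the functoriality for foams that the candidate requires, and deduced a positivity theorem. The remaining difficulty is coherence. The stack of two multicurves is a complex, and a cobordism of one of them acts on this complex only up to homotopy. To multiply complexes one needs all the higher homotopies.

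Monoidal categorifications are known for special surfaces. The one in~\cite{LNV} uses dg-enhanced KLRW algebras, an approach continued in~\cite{DN,Gu}. Allegretti, Kim and Shan~\cite{AKS} treat surfaces of genus zero with coherent sheaves on the varieties that define Coulomb branches. We know of no earlier construction for surfaces of arbitrary genus.

\subsection{The work in this paper}

Let $\Sigma$ be a compact connected oriented surface, possibly closed. We write $L*L'$ for the link $L'$ stacked above $L$.

\subsubsection{Categorification of the skein algebra (Sections~\ref{sec:cat} and~\ref{sec:main})}
We define a monoidal stable $\infty$-category $\cK(\Sigma)$ over $\bF_2$, with a grading shift $A$. Its product is exact in each variable and commutes with $A$. In particular, its homotopy category is a monoidal triangulated category.

\begin{thmA}
Every framed link $L\subset\Sigma\times\bR$ defines an object $\br L\in\cK(\Sigma)$, and the following hold.
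\begin{enumerate}
\item The isomorphism class of $\br L$ is an isotopy invariant, $\br\emptyset$ is the unit, and
\[\br{L*L'}\cong\br L\otimes\br{L'}.\]
\item Sending $L$ to the class of $\br L$ is an isomorphism of $\bZ[A^{\pm1}]$-algebras
\[\Sk(\Sigma)\cong K_0(\cK(\Sigma)).\]
\item There is an exact functor that sends $\br L$ to the Asaeda--Przytycki--Sikora complex of $L$ over $\bF_2$.
\end{enumerate}
\end{thmA}

\subsubsection{Handlebodies and the blob 2-category (Section~\ref{sec:boundary})}
If $\Sigma$ has boundary, then its thickening is a handlebody, and we can say more.

\begin{thmB}
Suppose that $\partial\Sigma\neq\emptyset$. The morphism complexes of $\cK(\Sigma)$ between multicurves are explicit bar complexes. They have no positive cohomology, and their $H^0$ is the Bar-Natan category of $\Sigma$. Up to monoidal equivalence, $\cK(\Sigma)$ does not depend on the choices made in its construction.
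\end{thmB}

\begin{thmC}
Suppose that $\partial\Sigma\neq\emptyset$. There is a category enriched in stable $\infty$-categories, with objects $r\in\bN$, whose Grothendieck category is the skein category of $\Sigma$.
\end{thmC}

For the annulus this categorifies the blob category over $\bZ[A^{\pm1},z]$, where $z$ is the core loop. Closed links recover annular Khovanov homology, as \cite[\S1.3.1]{LNV} expects of such a theory.

\subsubsection{Rigid functors (Section~\ref{sec:patterns})}
We never write down a higher homotopy. We cut $\Sigma$ into disks along parallel copies of a system of walls, and define $\cK(\Sigma)$ as a colimit of tensor products of Bar-Natan categories of disks. Every functor that occurs in this diagram, or in a product of any number of factors, is given by a simple picture. Over $\bF_2$ each of these functors has a \emph{contractible} space of automorphisms. It is therefore enough to check that the required diagrams commute up to some isomorphism, and this follows from isotopies of pictures. On a closed surface the walls have to cross, and we compensate by letting braid groups act along them.

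Several ingredients come from earlier work. That simple tangles have few automorphisms is the basis of the functoriality proofs of Khovanov~\cite{Kh} and Bar-Natan~\cite{BN}. Liu, Mazel-Gee, Reutter, Stroppel and Wedrich~\cite{LMRSW} used truncatedness of mapping spaces to construct a coherent braiding on Soergel bimodules. Derived gluing of skein theories is due to Morrison and Walker~\cite{MW}, and to~\cite{HRW} in the present setting. The non-negative grading used in Lemma~\ref{lem:APS} comes from~\cite{QW}.

\subsection{Possible future directions}

\subsubsection{Other coefficients}
We use $\bF_2$ in an essential way: it has no signs and no non-trivial units. We do not treat other coefficients. We also do not prove the conjecture of~\cite{QW} in its original form, which concerns $\mathfrak{gl}_2$ foams and an underived category.

\subsubsection{Positivity}
Our categories are stable, not abelian. A monoidal $t$-structure on a version in characteristic zero would be the natural way to explain the positivity in~\cite{Th,Qu}.

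\subsubsection{Comparisons}
For closed surfaces we do not compute the morphism complexes or prove independence of the walls. For the annulus we do not compare our category with the KLRW model, so the conjecture in~\cite[\S1.3.1]{LNV} about that model is not addressed here.

\section{Skein algebras and Bar-Natan categories}

\subsection{The skein algebra}
The module $\Sk(\Sigma)$ is spanned over $\bZ[A^{\pm1}]$ by isotopy classes of framed unoriented links in $\Sigma\times\bR$, modulo
\begin{equation}\label{eq:skein}
L=A\,L_0+A^{-1}L_1,\qquad L\sqcup\bigcirc=-(A^2+A^{-2})\,L .
\end{equation}
Here $L_0$ and $L_1$ are the two smoothings of a crossing. A \emph{multicurve} is a diagram without crossings. It is \emph{reduced} if none of its components bounds a disk. Reduced multicurves span $\Sk(\Sigma)$.

\subsection{Gradings}
Put $\Bbbk=\bF_2$. Our complexes are graded by
\[\Lambda=\{(i,j)\in(\tfrac12\bZ)^2 : i+j\in\bZ\},\]
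with differential of degree $(1,0)$. We call $i$ the cohomological degree, write $t^iq^j$ for the shift by $(i,j)$, and set $A=t^{-1/2}q^{-1/2}$. No signs are needed to tensor such complexes. The finite-dimensional ones form a symmetric monoidal stable $\infty$-category $\cV$ with $K_0(\cV)=\bZ[A^{\pm1}]$, in which $[t]=-1$ and $[q]=-A^{-2}$.

Let $\St$ be the $\infty$-category of small stable $\cV$-linear $\infty$-categories and exact $\cV$-linear functors. One may think of its objects as pretriangulated dg-categories. A dg-category $\cC$ has a \emph{hull} $\widehat\cC\in\St$, consisting of finite twisted complexes of shifted objects. We do not split idempotents. The facts we need about $\St$ are in Appendix~\ref{sec:toolbox}.

\subsection{Bar-Natan categories}
Let $S$ be an oriented surface and $P\subset\partial S$ a finite set. The objects of $\BN(S,P)$ are the flat (that is, crossingless) tangles in $S$ with boundary $P$. Morphisms are linear combinations of dotted cobordisms in $S\times[0,1]$, orientable or not, modulo isotopy and the usual local relations~\cite{BN}:
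\begin{itemize}
\item a sphere is $0$, a sphere with one dot is $1$, and two dots on one component give $0$;
\item a neck equals the sum of the two ways to cut it and dot one side.
\end{itemize}
The \emph{degree} of a cobordism $C$ is $|P|/2-\chi(C)+2\cdot\#\{\text{dots}\}$. A cobordism of degree $d$ is a grading-preserving map $a\to q^db$. All morphisms have cohomological degree $0$.

For a disk $D$ we put $\cK(D,P)=\widehat{\BN}(D,P)$, which is zero if $|P|$ is odd. A \emph{matching} is a flat tangle in $D$ without circles. Put $\sV=\Bbbk[x]/(x^2)$, with $x$ of degree $2$. We use three standard facts from~\cite{BN,Kh}.

\begin{enumerate}
\item[(B1)] A circle bounding a disk can be removed at the cost of tensoring with $q\oplus q^{-1}$. This space is a shift of $\sV$, and a dot on the circle acts on it by $x$. Thus matchings generate $\cK(D,P)$. If $X$ and $Y$ are matchings and $X\cup\overline Y$ has $c$ circles, then $\Hom(X,Y)$ is free of rank one over $\sV^{\otimes c}$, which acts by dots at points of $P$. A generator is the union $e_{X,Y}$ of $c$ undotted disks. It spans the lowest degree, and $e_{X,X}$ is the identity.
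\item[(B2)] A tangle diagram has a complex, compatible with planar gluing, in which each crossing is replaced by the saddle $AL_0\to A^{-1}L_1$. Its homotopy type is unchanged by the Reidemeister moves II and III. A kink of sign $\pm$ shifts it by $(Aq^{-1})^{\pm1}$.
\item[(B3)] Sliding a dot past a crossing changes the corresponding chain map by a homotopy.
\end{enumerate}
In (B3) the homotopy is the reverse saddle. There is no sign because $\Bbbk$ has characteristic $2$.

\subsection{The Asaeda--Przytycki--Sikora functor}
Let $Z$ be Khovanov's TQFT over $\Bbbk$, which sends a circle to $q\oplus q^{-1}$. It vanishes on orientable surfaces of positive genus, since a handle acts by $2x=0$. We extend it by zero to non-orientable surfaces, as in~\cite{TT}.

This is still a functor. Indeed, suppose that gluing two orientable surfaces creates a non-orientable component. Changing the gluing by reflections of circles creates an orientable component of positive genus instead, and does not change the composite linear map. The local relations also still hold. For a non-separating neck both sides vanish. For a separating neck the relation is the usual one in the orientable case, and both sides vanish otherwise.

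Let $\cT(\Sigma)$ be the quotient of $\BN(\Sigma,\emptyset)$ by the kernel of $Z$. So $\Hom_{\cT(\Sigma)}(a,b)$ is a graded subspace of $\Hom_\Bbbk(Z(a),Z(b))$.

Let $\cV_\Sigma$ be defined like $\cV$, with an additional grading by the free abelian group on the isotopy classes $\gamma$ of unoriented non-contractible simple closed curves. Write $y_\gamma$ for the corresponding shifts, so that $K_0(\cV_\Sigma)=\bZ[A^{\pm1}][y_\gamma^{\pm1}]$.

\begin{lem}\label{lem:APS}
There is an exact functor $W:\widehat\cT(\Sigma)\to\cV_\Sigma$ that sends a reduced multicurve with $m_\gamma$ components in the class $\gamma$ to an object of class $\prod_\gamma(y_\gamma+y_\gamma^{-1})^{m_\gamma}$.
\end{lem}

\begin{proof}
By (B1) it is enough to define $W$ on reduced multicurves. A cobordism between two of them has no disk components, and $Z$ turns its spheres into scalars. So morphisms are spanned by dotted unions of planar surfaces with at least two boundary circles each. These have degree $\geq0$. Those of degree $0$ are unions of undotted annuli, and the two ends of such an annulus are isotopic in $\Sigma$.

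Let $W(a)=Z(a)$, placed in degree $0\in\Lambda$. On a component of class $\gamma$, give the basis vectors $1$ and $x$ the weights $y_\gamma$ and $y_\gamma^{-1}$. An annulus acts as the identity, the pairing or the copairing of $\sV$, and each of these preserves the weights. Let $W$ agree with $Z$ on morphisms of degree $0$ and vanish on those of positive degree. This is a functor because there are no morphisms of negative degree.
\end{proof}

On a saddle, $W$ is the usual Khovanov map if all circles involved are contractible. It is the usual annular map if the saddle involves a contractible circle and curves of one class $\gamma$, and it is zero otherwise. Hence $W$ takes the cube of resolutions of a link diagram to the complex of~\cite{APS} over $\bF_2$, up to grading conventions.

\section{Patterns and rigid functors}\label{sec:patterns}

\subsection{Patterns}
A \emph{pattern} in a disk $D$ consists of finitely many disjoint horizontal disks in $D\times\bR$, called \emph{coupons}, and a tangle in their complement. The tangle ends on the boundaries of the coupons and on $\partial D\times\bR$. We require that it has no vertical tangent, and that its outer endpoints project injectively to a set $P\subset\partial D$. Isotopies of patterns are required to preserve these conditions.

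Shrink the coupons $(D_i,P_i)$ of a pattern $G$ and project. This gives a tangle diagram in a disk with holes. Gluing complexes into the holes defines a functor
\[\Phi_G:\bigotimes_i\cK(D_i,P_i)\longrightarrow\cK(D,P).\]
Inserting patterns into coupons corresponds to composing functors. We also allow a finite disjoint union of disks in place of $D$, and then take the tensor product of the functors.

A pattern is \emph{flat} if it projects injectively. It is an \emph{annular braid} if it has one coupon and its strands run monotonically from the coupon to the outer boundary. By (B2), the functor of an annular braid is an equivalence.

\begin{prop}\label{prop:isotopy}
The isomorphism class of $\Phi_G$ depends only on the isotopy class of $G$.
\end{prop}

\begin{proof}
In a generic isotopy with small coupons, the projections of two coupons never meet. The diagram then changes by planar isotopies, by Reidemeister moves II and III, and by passing a strand over or under a coupon. The first two kinds of move take place away from the inputs, so they give isomorphisms of functors.

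For the last kind we may work in a disk that contains one coupon $(D_1,P_1)$, its legs, and the moving strand. Let $\Phi$ and $\Phi'$ be the functors before and after the move. Each of them adds a disjoint arc to its input and then applies an annular braid. So both are faithful on cohomology, and for matchings $X,Y$ we have
\[H^*\Hom(\Phi X,\Phi Y)\cong\Hom(X,Y)\otimes\sV .\]
Moving the strand across $X$ by Reidemeister moves II gives a homotopy equivalence $\psi_X:\Phi X\to\Phi'X$. Hence $H^*\Hom(\Phi X,\Phi'Y)$ is also isomorphic to $\Hom(X,Y)\otimes\sV$. In particular it is concentrated in cohomological degree $0$. By Lemma~\ref{lem:nat}, it remains to show that $\psi$ is natural up to homotopy.

The classes $\psi_Y\circ\Phi(e_{X,Y})$ and $\Phi'(e_{X,Y})\circ\psi_X$ are non-zero, and they lie in the lowest degree of this space. That degree is one-dimensional over $\bF_2$, so they are equal. By (B3), both $\Phi$ and $\Phi'$ send a dot at a point of $P_1$ to a map homotopic to the dot at the outer end of the corresponding leg. This outer dot commutes with all morphisms. By (B1), these two cases prove naturality.
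\end{proof}

\subsection{Rigidity}

\begin{defn}
A functor $\Phi:\cC\to\cC'$ in $\St$ is \emph{rigid} if its connected component in the mapping space $\Map_\St(\cC,\cC')$ is contractible.
\end{defn}

Call a pattern \emph{layered} if it is obtained by placing flat patterns without closed strands at different heights, and then attaching an annular braid on the outside.

\begin{prop}\label{prop:rigid}
Let $G$ be a pattern in a finite disjoint union of disks. Suppose that in each disk it is isotopic to a flat pattern without closed strands, surrounded by an annular braid. Then $\Phi_G$ is rigid. This applies to all layered patterns.
\end{prop}

\begin{proof}
For the last claim, shrink the layers and move them, each at its own height, into disjoint sectors of a smaller disk. There they form one flat pattern. Outside the smaller disk their strands can be taken monotone in the radial direction, so they form an annular braid.

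Composing with an equivalence preserves rigidity. So we may assume that $G$ is flat, and also that the source of $\Phi_G$ is non-zero. Then $\Phi_G$ comes from a functor between categories concentrated in cohomological degree $0$. By Lemma~\ref{lem:nat}, the higher homotopy groups of its component vanish, and the fundamental group consists of the ordinary natural automorphisms $\eta$ of degree $0$.

Let $X$ be a tuple of matchings, one for each coupon. Then $\Phi_GX$ is the union of a tuple of matchings $Y$ and some number $c$ of circles. By (B1),
\[\End(\Phi_GX)=\End(Y)\otimes\End_\Bbbk(\sV^{\otimes c}).\]
Each circle runs through a coupon, so a dot on it is the image of an endomorphism of $X$. Thus $\eta_X$ commutes with the dots on all the circles. The commutant of $\sV^{\otimes c}$ in $\End_\Bbbk(\sV^{\otimes c})$ is $\sV^{\otimes c}$, so $\eta_X\in\End(Y)\otimes\sV^{\otimes c}$. The degree $0$ part of this algebra is $\Bbbk$. As $\eta_X$ is invertible and $\Bbbk=\bF_2$, it is the identity.
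\end{proof}

\section{The monoidal category of a surface}\label{sec:cat}

\subsection{Walls and labels}

\begin{defn}
If $\partial\Sigma\neq\emptyset$, a \emph{wall system} $\Gamma$ is a finite family of disjoint oriented properly embedded arcs that cuts $\Sigma$ into disks. If $\Sigma$ is closed, it is a finite family of oriented simple closed curves in general position that cuts $\Sigma$ into disks, and in which every curve meets another one.
\end{defn}

Fix a wall system. Choose parallel push-offs $\Gamma_s$, for $s\in[0,1]$, which form a square grid near each double point. Every point of $\Sigma$ lies on at most two of the $\Gamma_s$.

For $p\geq0$ let $\Gamma^p=\Gamma_{s_0}\cup\dots\cup\Gamma_{s_p}$, where $s_0<\dots<s_p$. Its double points cut it into oriented \emph{segments}, which form a set $E_p$. It cuts $\Sigma$ into disks, which we call \emph{cells}. Up to isotopy, nothing depends on the $s_i$.

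Let $\mathbf L$ be the following strict monoidal groupoid, with objects $n\in\bN$ and product given by addition.
\begin{itemize}
\item If $\partial\Sigma\neq\emptyset$, it has only identity morphisms.
\item If $\Sigma$ is closed, it is the braid groupoid: the automorphism group of $n$ is the braid group $B_n$, and braids are multiplied by juxtaposition.
\end{itemize}
Put $\cL_p=\mathbf L^{E_p}$, with the componentwise product. An object $\ell$ of $\cL_p$ is a \emph{label}. It marks $\ell(e)$ points on each segment $e$, and so a set $P_D(\ell)$ on the boundary of each cell $D$. We define
\[F(\ell)=\bigotimes_{\text{cells }D}\cK(D,P_D(\ell)).\]
Let $G(\ell)$ be the flat graph in $\Sigma$ that has a slightly shrunken copy of each cell as a coupon, and a short strand through each marked point.

A morphism $f$ of $\cL_p$ is viewed as a motion of the marked points inside the strips $e\times\bR$. It starts and ends at configurations that project injectively to $e$. For a given number of points these configurations form a contractible space, so such a motion determines a braid.

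\subsection{The simplicial structure}
Let $\alpha:[p']\to[p]$ be order-preserving. Draw the $i$-th copy of $\Gamma$ in $\Gamma^{p'}$ very close to the $\alpha(i)$-th copy in $\Gamma^p$, keeping the new copies in order. In this way $\alpha$ erases some copies and repeats others.

Each new segment runs along a sequence $e_1,\dots,e_m$ of old segments, possibly empty. Taking the product in $\mathbf L$ along this sequence defines a functor $\alpha^*:\cL_p\to\cL_{p'}$. On objects, $\alpha^*\ell$ records the intersections of $G(\ell)$ with the new segments. We have $(\alpha\alpha')^*=\alpha'^*\alpha^*$.

If $\partial\Sigma\neq\emptyset$, then always $m=1$, and $\alpha^*$ is strictly monoidal. If $\Sigma$ is closed, the labels $\alpha^*(\ell\ell')$ and $(\alpha^*\ell)(\alpha^*\ell')$ list the points in different orders. We identify them by the shuffle braid in which the strands of $\ell'$ pass above those of $\ell$. Consider braids made of several groups of parallel strands, each group lying above the previous ones. Such a braid is determined by its permutation, and every coherence condition compares two such braids. So in both cases $\cL_\bullet$ is a simplicial monoidal groupoid.

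\subsection{Operations}
An \emph{operation} $\phi=(\alpha,f):(\ell_1,\dots,\ell_k)\to\ell'$, with $k\geq0$, $\ell_i\in\cL_p$ and $\ell'\in\cL_{p'}$, consists of a map $\alpha:[p']\to[p]$ and a morphism
\[f:(\alpha^*\ell_1)\cdots(\alpha^*\ell_k)\longrightarrow\ell'\]
in $\cL_{p'}$. Operations $\phi_1,\dots,\phi_m$ with a common $\alpha$ can be composed with an operation that has their targets as inputs. This uses the monoidal structure of the functors $\alpha^*$.

The \emph{picture} of $\phi$ in $\Sigma\times\bR$ is made in three steps.
\begin{enumerate}
\item Place $G(\ell_i)$ at height $i$, and draw the walls $\Gamma^{p'}$ as prescribed by $\alpha$.
\item \emph{Sort} the points on each new segment. That is, slide the strands along the segment, each at its own height, until the points of height $i$ precede those of height $i+1$ for all $i$.
\item Move these points by the braid $f$, dragging the strands with them.
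\end{enumerate}
The isotopies in (2) and (3) preserve the thickened new walls, and are supported near the segments, away from the double points. Cutting the picture along the new walls gives a pattern in each new cell, and hence a functor
\[\Phi_\phi:F(\ell_1)\otimes\dots\otimes F(\ell_k)\longrightarrow F(\ell').\]
The graphs $G(\ell_i)$ have no closed strands. So all these patterns are layered, and $\Phi_\phi$ is rigid by Proposition~\ref{prop:rigid}.

\begin{lem}\label{lem:compose}
Up to isomorphism, $\phi\mapsto\Phi_\phi$ preserves identities and composition.
\end{lem}

\begin{proof}
The claim for identities is clear. Consider operations $\phi_1,\dots,\phi_m$ over $\alpha$, followed by $\phi'=(\alpha',f')$. There are initial, intermediate and final walls. The coupons in the picture of $\phi'$ are copies of the intermediate cells. Inserting the patterns of $\phi_j$ into those at height $j$ reassembles the picture of $\phi_j$. The result is therefore obtained from the initial graphs $G(\ell_i)$, stacked in order, by performing the isotopies that define the $\phi_j$ and then those that define $\phi'$.

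An isotopy along an intermediate wall erased by $\alpha'$ does not meet the final walls. Along an intermediate wall that is kept, we let the isotopy move all of its copies simultaneously. Then the whole isotopy preserves the final walls.

On a final segment, this isotopy first sorts and braids the points of each $\phi_j$, separately on each intermediate segment. It then sorts the $m$ groups and applies $f'$. Sorting traces exactly the shuffle braids used to compose operations. So the points trace the same braid as in the picture of the composite operation.

Finally, an isotopy in which the endpoints are allowed to move in $\partial D\times\bR$ changes a pattern in $D$ only by attaching the annular braid that they trace. Hence the two constructions give isotopic patterns in every final cell. Proposition~\ref{prop:isotopy} concludes the proof.
\end{proof}

\subsection{The definition}
We have assigned rigid functors to all operations, compatibly with composition up to isomorphism. By Proposition~\ref{prop:algebra}, these data lift to a simplicial associative algebra $C_\bullet$ in $\St$, with
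\[C_p=\colim_{\ell\in\cL_p}F(\ell).\]
Its simplicial maps and multiplication are induced by the functors $\Phi_\phi$. If $\partial\Sigma\neq\emptyset$, then $C_p$ is simply the direct sum of the $F(\ell)$.

\begin{defn}
The \emph{categorified skein algebra} is $\cK(\Sigma)=\colim_{\Delta^{\mathrm{op}}}C_\bullet$.
\end{defn}

Since $\Delta^{\mathrm{op}}$ is sifted, this colimit is the same in $\St$ and in associative algebras in $\St$ \cite[\S3.2.3]{HA}. Thus $\cK(\Sigma)$ is monoidal, and the canonical functor $C_0\to\cK(\Sigma)$ is monoidal.

Let $\cI_1$ be the category whose objects are all labels and whose morphisms are the operations with $k=1$. Then $\cK(\Sigma)=\colim_{\cI_1}F$. We write $u$ for the canonical functors $F(\ell)\to\cK(\Sigma)$.

\section{The categorification theorem}\label{sec:main}

\subsection{The object of a link}
Let $L$ be a link diagram in general position. For almost every $s$, it is transverse to $\Gamma_s$, avoids the double points of $\Gamma_s$, and has no crossing on $\Gamma_s$. We then call $s$ \emph{admissible}. Cutting $L$ along $\Gamma_s$ gives a label $\ell\in\cL_0$ and a tangle diagram in each cell. Let $\br L_s\in\cK(\Sigma)$ be the image under $u$ of the tensor product of their complexes.

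\begin{prop}\label{prop:link}
The isomorphism class $\br L$ of $\br L_s$ does not depend on $s$, and it is an invariant of the framed link. Moreover, the classes $[\br L]\in K_0(\cK(\Sigma))$ satisfy the relations~\eqref{eq:skein}.
\end{prop}

\begin{proof}
Suppose that $s<s'$ are admissible and that $L$ avoids the double points of $\Gamma_s\cup\Gamma_{s'}$. Cutting along both wall systems gives an object of $F(\ell)$ for a label $\ell\in\cL_1$. By (B2), the two face maps send it to the objects obtained by cutting along $\Gamma_s$ and along $\Gamma_{s'}$. These become isomorphic in the colimit. Any two admissible values can be compared in this way with a generic third one.

A point of $\Sigma$ lies on at most two of the $\Gamma_s$. Hence $\Sigma$ is covered by small open sets, each of which is disjoint from $\Gamma_s$ for all $s$ in some interval. Diagrams of isotopic framed links are related by a finite sequence of moves, each supported in a disk in one of these sets. The moves are planar isotopies, Reidemeister moves II and III, and the insertion of two kinks of opposite signs. For each move, choose an admissible $s$ for which it takes place inside a cell. Invariance then follows from (B2).

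In the same way we may assume that a given crossing, or a small trivial circle, lies inside a cell. The complex of a crossing is an extension of $A\br{L_0}$ and $A^{-1}\br{L_1}$, and a trivial circle contributes $[q]+[q^{-1}]=-A^{-2}-A^2$.
\end{proof}

\subsection{Gluing the cells}

\begin{prop}\label{prop:glue}
There is an exact functor $R:\cK(\Sigma)\to\widehat\cT(\Sigma)$ that sends $\br L$ to the cube of resolutions of $L$.
\end{prop}

\begin{proof}
Gluing the cells together defines $R_\ell:F(\ell)\to\widehat\cT(\Sigma)$ for every label $\ell$. Let $\phi=(\alpha,f):\ell\to\ell'$ be a morphism of $\cI_1$. The functor $R_{\ell'}\Phi_\phi$ is given by the picture of $\phi$, uncut. This picture differs from $G(\ell)$ only in that the braid $f$ appears on one side of each segment and its inverse on the other side. They cancel by Reidemeister moves II away from the coupons. So $R_{\ell'}\Phi_\phi\cong R_\ell$.

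Each $R_\ell$ is rigid, by the argument of Proposition~\ref{prop:rigid}. Indeed, Lemma~\ref{lem:nat} reduces the claim to ordinary natural automorphisms of degree $0$. Such an automorphism acts on $Z(R_\ell X)$, a shift of $\sV^{\otimes c}$, and commutes with all dots, so it is the identity. The same argument applies to the identity functor of $\widehat\cT(\Sigma)$.

Now apply Lemma~\ref{lem:lift} to $\cI_1$ with a terminal object adjoined. The lift is a cocone with vertex $\widehat\cT(\Sigma)$. By uniqueness of lifts, its restriction to $\cI_1$ is the diagram $F$. It induces the required functor.
\end{proof}

\subsection{The Grothendieck ring}

\begin{thm}\label{thm:main}
Let $\Sigma$ be a compact connected oriented surface.
\begin{enumerate}
\item The isomorphism class of $\br L\in\cK(\Sigma)$ is an isotopy invariant of framed links, $\br\emptyset$ is the unit, and $\br{L*L'}\cong\br L\otimes\br{L'}$.
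\item The map $L\mapsto[\br L]$ is an isomorphism of $\bZ[A^{\pm1}]$-algebras $\Sk(\Sigma)\to K_0(\cK(\Sigma))$.
\item The exact functor $WR$ sends $\br L$ to the Asaeda--Przytycki--Sikora complex of $L$ over $\bF_2$.
\end{enumerate}
\end{thm}

\begin{proof}
(1) Invariance is Proposition~\ref{prop:link}. The unit comes from the operation with $k=0$, whose picture is empty. Cut $L$ and $L'$ along the same $\Gamma_s$, obtaining objects of $F(\ell)$ and $F(\ell')$. Their product is computed by $\Phi_\phi$, where $\phi:(\ell,\ell')\to\ell\ell'$ has both $\alpha$ and $f$ equal to the identity. Inserting the pieces of $L$ and $L'$ into the picture of $\phi$ gives a diagram of $L*L'$, cut along $\Gamma_s$.

(3) This follows from Proposition~\ref{prop:glue} and the description of $W$ on saddles.

(2) By Proposition~\ref{prop:link} and (1), we have a homomorphism of algebras. A colimit in $\St$ is generated, under cones and shifts, by the images of the terms of the diagram. Every functor $C_p\to\cK(\Sigma)$ factors through $C_0$, and each $F(\ell)$ is generated by tuples of matchings. So $\cK(\Sigma)$ is generated by the objects $\br a$ for multicurves $a$, and the homomorphism is surjective.

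Now compose it with the map induced by $WR$ on Grothendieck groups. By Lemma~\ref{lem:APS}, a reduced multicurve is sent to $\prod_\gamma(y_\gamma+y_\gamma^{-1})^{m_\gamma}$. The numbers $m_\gamma$ determine its isotopy class, and these Laurent polynomials are linearly independent over $\bZ[A^{\pm1}]$. Reduced multicurves span $\Sk(\Sigma)$, so the homomorphism is injective.
\end{proof}

\section{Handlebodies and the blob 2-category}\label{sec:boundary}

In this section $\partial\Sigma\neq\emptyset$. The walls are then disjoint arcs, and no braids occur in operations. The functors $\Phi_\phi$ with $k=1$ are ordinary gluings of flat tangles. By uniqueness in Lemma~\ref{lem:lift}, the simplicial object underlying $C_\bullet$ is the hull of the evident simplicial object given by gluing. In particular $R$ lifts to a functor
\[\widetilde R:\cK(\Sigma)\to\widehat{\BN}(\Sigma,\emptyset),\]
which sends $\br L$ to Bar-Natan's complex of $L$.

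\subsection{Morphism complexes}
For labels $\ell,\ell'\in\cL_0$, let $\cB(\ell,\ell')$ be the tensor product, over the walls $e$, of the Bar-Natan categories of rectangles with $\ell(e)$ points on one side and $\ell'(e)$ points on the opposite side. Let $a\in F(\ell)$ and $b\in F(\ell')$ be tuples of flat tangles. For $X\in\cB(\ell,\ell')$, write $X\cdot a$ for the result of gluing $X$ to $a$ along one side of each wall, and $b\cdot X$ for the result of gluing $X$ to $b$ along the other side. These two tuples of tangles have the same endpoints.

\begin{thm}\label{thm:hom}
The complex $\Hom_{\cK(\Sigma)}(ua,ub)$ is the derived coend
\[\int^{X\in\cB(\ell,\ell')}\Hom(X\cdot a,\ b\cdot X).\]
Explicitly, it is the bar complex whose term of cohomological degree $-n$ is
\[\bigoplus_{X_0,\dots,X_n}\Hom(X_0,X_1)\otimes\dots\otimes\Hom(X_{n-1},X_n)\otimes\Hom(X_n\cdot a,\ b\cdot X_0),\]
where the $X_i$ are tuples of matchings. The functor $\widetilde R$ identifies its $H^0$ with the corresponding morphism space of $\BN(\Sigma,\emptyset)$. Moreover, $\widetilde R$ is conservative.
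\end{thm}

This is the gluing formula by which the dg-categories of~\cite{HRW} are defined.

\begin{proof}
Pass to Ind-completions. Then $\cK(\Sigma)$ becomes the limit of the $C_p$ along the right adjoints of the simplicial maps. We use~\cite[Theorem 4.7.5.2]{HA}. It says that if the face maps $d_0$ commute with the right adjoints of the remaining simplicial operators, via the canonical base change maps, then the right adjoint $u^R$ of $u:C_0\to\cK(\Sigma)$ satisfies $u^Ru\simeq d_0d_1^R$.

It suffices to check the hypothesis on faces and degeneracies. A degeneracy inserts a strip, and a face erases one copy of the walls. The condition is clear when the operator and $d_0$ involve different tensor factors, which covers degeneracies and non-adjacent faces. For an adjacent face $d$, we need $d^R$ to commute with gluing a flat tangle $X$ on the outer side of one of the two pieces that $d$ merges. The functor $d^R$ is precomposition of presheaves with $d$. Gluing $X$ has a left adjoint, namely gluing a shift $X^\vee$ of the reflected tangle. So on presheaves it is precomposition with gluing $X^\vee$. These two precompositions commute, as required.

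An object of $C_1$ is built from pairs $(Y,X)$, where $X$ lies in the strips and $Y$ in the other cells. The two faces send such a pair to $Y\cdot X$ and $X\cdot Y$. Therefore
\begin{align*}
\Hom(ua,ub)&\simeq\int^{X,Y}\Hom(a,Y\cdot X)\otimes\Hom(X\cdot Y,b)\\
&\simeq\int^{X}\Hom(X\cdot a\cdot X^\vee,b)\simeq\int^{X}\Hom(X\cdot a,\ b\cdot X).
\end{align*}
The second step uses the adjunction and the Yoneda lemma in $Y$. The third uses the adjunction again.

The group $H^0$ is the ordinary coend, and $\widetilde R$ acts on it by gluing cobordisms along the disks $e\times[0,1]$. This map is an isomorphism by the usual cutting argument (compare~\cite{HRW}). A generic cobordism meets these disks in a flat tangle $X$. Isotopies across the disks give the coend relations, and every local relation can be moved off the disks.

Finally, $\cK(\Sigma)$ is the hull of a dg-category without positive cohomology, and $\widetilde R$ is induced by the projection to $H^0$. It is thus the weight complex functor of a bounded weight structure, which is conservative~\cite[Theorem 3.3.1]{Bo}.
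\end{proof}

\subsection{Independence of the walls}

\begin{thm}\label{thm:indep}
Up to monoidal equivalence, $\cK(\Sigma)$ does not depend on the wall system.
\end{thm}

\begin{proof}
Every wall system contains one that cuts $\Sigma$ into a single disk. Any two of the latter are related by isotopies, arc slides and reversals of arcs. A slide or a reversal can be performed by adding the new arc and then removing the old one. So it suffices to compare wall systems $\Gamma$ and $\Gamma'=\Gamma\cup\{e\}$.

Allow further operations, from labels for $\Gamma'$ to labels for $\Gamma$, that also erase all copies of $e$. Their patterns are layered, and Lemma~\ref{lem:compose} holds with the same proof. Proposition~\ref{prop:algebra}, applied with $\cJ=\Delta^{\mathrm{op}}\times[1]$, gives a map of simplicial algebras $C'_\bullet\to C_\bullet$. We show that it induces an equivalence on colimits.

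The simplicial object $C'_\bullet$ is the diagonal of a bisimplicial one, in which the copies of $e$ are counted separately. Fix the number of copies of $\Gamma$ and their labels. The arc $e$ divides a cell $D$ into disks $D_1$ and $D_2$. In the $e$-direction we obtain the two-sided bar construction that glues $D_1$ to $D_2$ over the 2-category of rectangles. Regard $D_2$ as a rectangle, with all its other marked points on the side opposite to $e$. Then the categories attached to $D_2$ form a representable module over this 2-category. So the bar construction has an extra degeneracy, and its colimit is the category attached to $D$.
\end{proof}

\subsection{Tangles}
Fix an interval $J\subset\partial\Sigma$ away from the walls and their push-offs. Let $\Sk_\Sigma(r,s)$ be the skein module of framed tangles in $\Sigma\times\bR$ with $r+s$ endpoints on $J$. We compose two tangles by stacking them, with their endpoints side by side on $J$, and joining the last $s$ endpoints of the lower one to the first $s$ endpoints of the upper one by nested caps. This defines the \emph{skein category} $\Sk_\Sigma$, with objects $r\in\bN$.

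\begin{thm}\label{thm:tangles}
There is a category $\mathfrak B_\Sigma$ enriched in $\St$, with objects $r\in\bN$ and with $\mathfrak B_\Sigma(0,0)=\cK(\Sigma)$ as a monoidal category. Every tangle $T$ defines an object $\br T$, composition of tangles corresponds to composition in $\mathfrak B_\Sigma$, and $T\mapsto[\br T]$ is an isomorphism of $\bZ[A^{\pm1}]$-linear categories
\[\Sk_\Sigma\cong K_0(\mathfrak B_\Sigma).\]
\end{thm}

\begin{proof}
Define $F(\ell;r,s)$ like $F(\ell)$, with $r+s$ more marked points on $J$. They belong to a single cell $D_0$, and in the graph $G(\ell)$ they are joined to the coupon of $D_0$. The inputs of an operation now carry composable pairs $(r_0,r_1),\dots,(r_{k-1},r_k)$. In its picture we also sort the points on $J$, and then join consecutive heights by nested caps. For $k=0$ we take $r_0$ nested arcs.

In $D_0$, shrink the layers and put them in a row along $J$, with their legs to $J$ pointing towards it. The caps then have no crossings, and they create no closed strand. The pattern is therefore a flat one surrounded by an annular braid, and Proposition~\ref{prop:rigid} applies.

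Lemma~\ref{lem:compose} needs one addition. A cap made at the first stage of a composition can be pulled back along its strands to $J$, because every other layer lies entirely above it or entirely below it. If one of the operations has $k=0$, we also straighten the resulting zigzags. The many-object form of Proposition~\ref{prop:algebra}, followed by the colimit over $\Delta^{\mathrm{op}}$, now defines $\mathfrak B_\Sigma$.

Proposition~\ref{prop:link} and the proof of Theorem~\ref{thm:main} apply to tangle diagrams. They give a functor $\Sk_\Sigma\to K_0(\mathfrak B_\Sigma)$ that is surjective on morphisms. It remains to prove injectivity. If $r+s$ is odd, then $\Sk_\Sigma(r,s)=0$. Otherwise, attach $(r+s)/2$ bands to $\Sigma$ along $J$, joining the endpoints in consecutive pairs, and call the result $\Sigma'$. Gluing the cells and closing up along the cores of the bands gives an exact functor $\mathfrak B_\Sigma(r,s)\to\widehat\cT(\Sigma')$.

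The module $\Sk_\Sigma(r,s)$ is spanned by flat tangles without contractible circles. The closure of such a tangle meets each co-core exactly once. It is therefore reduced, and in minimal position with respect to the co-cores. So non-isotopic tangles have non-isotopic closures, and Lemma~\ref{lem:APS} for $\Sigma'$ shows that their classes are linearly independent.
\end{proof}

\begin{rem}
Let $\Sigma$ be the annulus, with $J$ on its outer boundary. The core loop $z$ can be pushed to the inner boundary, so $\Sk_\Sigma$ is linear over $\bZ[A^{\pm1},z]$. It is the category of tangles with one pole, before the loop around the pole is given a value~\cite{ILZ}. Write $v$ for the parameter called $q$ in~\cite{LNV}, which is $A^2$ or $A^{-2}$ according to the winding convention. Setting $z=-(\lambda v+\lambda^{-1}v^{-1})$ and extending scalars gives the blob category of~\cite[\S2.2]{LNV}. Its generator $\xi$ is the arc that goes around the hole.

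Thus $\mathfrak B_\Sigma$ is a blob 2-category whose morphism categories are built from Bar-Natan categories of disks. For a closed link, $WR\br L$ is the annular Khovanov complex over $\bF_2$.
\end{rem}

\appendix
\section{Homological toolbox}\label{sec:toolbox}

\subsection{Stable categories}
We define $\St$ as the $\infty$-category of $\cV$-modules in small stable $\infty$-categories. It has all colimits, and its tensor product preserves them in each variable~\cite[\S4.8]{HA}. The hull of a tensor product of dg-categories is the tensor product of their hulls.

A colimit in $\St$ is generated by the images of the terms of the diagram. Indeed, the universal cocone factors through the full stable subcategory that they generate under grading shifts, so the identity functor does too.

Let $\cC$ be a dg-category. An exact functor out of $\widehat\cC$ is determined by its restriction to $\cC$. The natural transformations $\Phi\to\Phi'$ between two such functors form the Hochschild complex~\cite{To,Fa}
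\[\Nat(\Phi,\Phi')=\prod_{n\geq0}\ \prod_{X_0,\dots,X_n}\Hom\bigl(\cC(X_0,X_1)\otimes\dots\otimes\cC(X_{n-1},X_n),\ \Hom(\Phi X_0,\Phi'X_n)\bigr)[-n].\]
At the point $\Phi$ of the mapping space, $\pi_1$ is the group of units of $H^{(0,0)}\Nat(\Phi,\Phi)$, and $\pi_{i+1}=H^{(-i,0)}\Nat(\Phi,\Phi)$ for $i\geq1$.

\begin{lem}\label{lem:nat}
Suppose that $\cC$ is concentrated in cohomological degree $0$, and that the same holds for $H^*\Hom(\Phi X,\Phi'Y)$ for all $X,Y\in\cC$. Then $\Nat(\Phi,\Phi')$ has no negative cohomology. Its $H^0$ is the space of ordinary natural transformations between the induced functors from $\cC$ to the homotopy category.
\end{lem}

\begin{proof}
Filter the Hochschild complex by $n$. The filtration is complete, and the first page of the spectral sequence is concentrated in a single row. That row is the ordinary Hochschild complex, which starts in degree $0$.
\end{proof}

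\subsection{Lifting rigid diagrams}

\begin{lem}\label{lem:lift}
Let $\cI$ be an ordinary category, $\cW$ an $\infty$-category, and $F_0:\cI\to h\cW$ a functor to its homotopy category. Suppose that $F_0$ sends every morphism to a contractible component of a mapping space of $\cW$. Then the space of lifts $\cI\to\cW$ of $F_0$ is contractible.
\end{lem}

\begin{proof}
Lifts are sections of the projection $\cI\times_{h\cW}\cW\to\cI$. This projection is essentially surjective. On mapping spaces, its fibre over a morphism $g$ is the component $F_0(g)$, which is contractible. So it is an equivalence.
\end{proof}

\begin{prop}\label{prop:algebra}
Let $\cJ$ be a small category and $j\mapsto\cL_j$ a $\cJ$-diagram of monoidal groupoids. Suppose we are given the following data:
\begin{itemize}
\item an object $F(\ell)\in\St$ for every $j$ and every $\ell\in\cL_j$;
\item an isomorphism class of rigid functors $F(\ell_1)\otimes\dots\otimes F(\ell_k)\to F(\ell')$ for every $g:j\to j'$ and every morphism $g(\ell_1)\cdots g(\ell_k)\to\ell'$ in $\cL_{j'}$.
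\end{itemize}
Suppose that these classes respect identities and composition. Then there is a functor $\cJ\to\Alg(\St)$, sending $j$ to $\colim_{\cL_j}F$, whose multiplications and transition maps are induced by the given functors.

The same holds with monoidal groupoids replaced by categories enriched in groupoids on a fixed set of objects, and algebras replaced by $\St$-enriched categories on that set.
\end{prop}

\begin{proof}
Let $\mathrm{Ass}$ be the category of operators of the non-symmetric associative operad, and let $\St^\otimes\to\mathrm{Ass}$ be the monoidal $\infty$-category $\St$. Let $\cI\to\cJ\times\mathrm{Ass}$ be the Grothendieck construction of $(j,k)\mapsto\cL_j^k$. It is an ordinary category, and the data define a functor $\cI\to h(\St^\otimes)$ over $\mathrm{Ass}$.

The components of the mapping spaces of $\St^\otimes$ are products of components of spaces of functors out of tensor products. So Lemma~\ref{lem:lift} gives a lift $\cI\to\St^\otimes$. The lift preserves inert morphisms, since this can be checked in the homotopy category. It is therefore a coherent family of lax monoidal functors $\cL_j\to\St$, that is, a section of the cartesian fibration over $\cJ$ with fibres $\Alg_{\cL_j}(\St)$.

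Each restriction functor $\Alg(\St)\to\Alg_{\cL_j}(\St)$ has a left adjoint, given by operadic left Kan extension; see \cite[\S3.1.3]{HA} and \cite[Appendix A]{GH}. Since $\cL_j$ is monoidal, on underlying objects this adjoint is the colimit over $\cL_j$. The fibrewise left adjoints assemble to a relative left adjoint~\cite[Proposition 7.3.2.6]{HA}. Applying it to our section gives the required functor.

For the last statement, replace $\mathrm{Ass}$ by the non-symmetric operad whose algebras are the enriched categories on the given set of objects~\cite{GH}.
\end{proof}

\end{document}
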